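\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Nil}{\mathcal{N}_1(\mathfrak{g})}
\newcommand{\Orb}{\overline{\mathcal{O}}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\VG}{V_{G_{(1)}}}

\begin{document}

\title{Complexity of simple modules for finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complexity of every simple module, in the defining characteristic, for a finite Chevalley group over $\mathbb{F}_{p^r}$ when $p$ is odd and at least the Coxeter number $h$. The twisted groups are included when $p>\delta(h-1)$, where $\delta$ is the order of the twist. The answer is a maximum, over abelian ideals of a Borel subalgebra, of dimensions of intersections with closures of Richardson orbits. We evaluate it for the general linear, unitary and symplectic groups. For larger $p$ we determine the whole support variety. No character formula for the simple modules is used.
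\end{abstract}

\maketitle

Let $G$ be a reductive group over an algebraically closed field $k$ of characteristic $p>0$, and let $F$ be the Frobenius endomorphism of a rational structure over $\Fq$, where $q=p^r$. The complexity $c_{G^F}(M)$ of a $kG^F$-module $M$ is the rate of growth of its minimal projective resolution, or equivalently the dimension of its support variety. By a theorem of Steinberg the simple $kG^F$-modules are restrictions of the simple $G$-modules $L(\lambda)$, with $\lambda=\lambda_0+p\lambda_1+\cdots+p^{r-1}\lambda_{r-1}$ and each $\lambda_i$ restricted. The periodic ones were classified in \cite{JJ} and \cite{FJ}. As far as we know, the complexity of $L(\lambda)$ has otherwise been found only in special cases.

The standard approach compares $G^F$ with the Frobenius kernels of $G$. Lin and Nakano \cite{LN} proved that $c_{G(\mathbb{F}_p)}(M)\le\frac12c_{G_{(1)}}(M)$ for every rational module $M$, and Levy, Ngo and \v{S}ivic \cite{LNS} obtained the analogue for $G(\Fq)$ and $G_{(r)}$. Carlson, Lin and Nakano \cite{CLN} used an exponential map to compare the support varieties themselves, under hypotheses on $p$ and on the module, and Friedlander \cite{F} extended their work from $\mathbb{F}_p$ to $\Fq$. Sobaje \cite{So2} then constructed a canonical exponential map in all pretty good characteristics, with the aim of extending support variety computations. For $G_{(1)}$, Nakano, Parshall and Vella \cite{NPV} showed that the support variety of the induced module $H^0(\lambda)$ is the closure $\Orb_\lambda$ of a Richardson orbit. Drupieski, Nakano and Parshall \cite{DNP} showed the same for $L(\lambda)$ whenever Lusztig's character formula holds, but that formula can fail for primes far larger than the Coxeter number $h$ \cite{Wi}.

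Our main result, Theorem \ref{main}, says that if $G$ is split and $p\ge h$ is odd, then
\[
c_{G(\Fq)}(L(\lambda))=\max_{\fa}\ \sum_{i=0}^{r-1}\dim\,(\fa\cap\Orb_{\lambda_i}),
\]
where $\fa$ runs over the finitely many abelian ideals of a Borel subalgebra. There is a formula of the same shape for the twisted groups. For $GL_n(q)$ the right hand side equals
\[
\sum_{i=0}^{r-1}\kappa_i(n-\kappa_i),\qquad \kappa_i=\min\left(n-m_i,\lfloor n/2\rfloor\right),
\]
where $m_i$ is the largest number of coordinates of $\lambda_i+\rho$ that are congruent to one another modulo $p$. The formula comes from an upper bound, valid for arbitrary rational modules, which sharpens that of Lin and Nakano and is attained when the weights of the module are not too large. For the classical groups we also work out the unitary and symplectic cases.

There are two limits to what we prove. Some condition on $p$ is necessary, since the formula fails for $GL_4(2)$. Also, although $p\ge h$ suffices for the dimension of the support variety, we describe the entire variety only when $p>\langle\rho,2\rho^\vee\rangle$.

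Section 1 fixes notation. Section 2 uses the exponential map to compute rank varieties of rational modules on elementary abelian subgroups, and reduces the question of complexity to abelian ideals. Section 3 supplies the information about $G_{(1)}$ that we need, by deforming a nilpotent element to a semisimple one with the help of the Casimir operator. Section 4 contains the main theorem, its explicit forms, and the example of $GL_4(2)$.

\section{Preliminaries and Notation}

Throughout, $G$ is either $GL_n$ with $n\ge2$, or a simple simply connected group not of type $A$, and $p$ is good for $G$. In particular $p$ is pretty good for $G$, and $\fg=Lie(G)$ has a nondegenerate invariant symmetric form defined over $\mathbb{F}_p$. Nothing is lost by omitting $SL_n$. Indeed, $SL_n(q)$ and $SU_n(q)$ have index prime to $p$ in $GL_n(q)$ and $GU_n(q)$, and their simple modules are restrictions.

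Fix a split maximal torus $T$ and a Borel subgroup $B=TU$, with Lie algebras $\ft$ and $\ft\oplus\fu$, such that the roots of $U$ are the positive roots of the root system $\Phi$. We write $2\rho$ and $2\rho^\vee$ for the sums of the positive roots and coroots, and $\alpha_0^\vee$ for the highest coroot, so that $\langle\rho,\alpha_0^\vee\rangle=h-1$.

Let $F_0$ be the split Frobenius endomorphism over $\mathbb{F}_p$. We take $F=\sigma F_0^r$, where $\sigma$ is a pinned automorphism of order $\delta\in\{1,2,3\}$, and for $GL_n$ is trivial or defines $GU_n(q)$. The maps $F_0$ and $F$ also act semilinearly on $\fg$. Let $S$ be the largest $\Fq$-split subtorus of $T$, so $S=T$ if $\delta=1$. The weight spaces of $S$ on $\fu$ are the sums of root spaces over the $\sigma$-orbits of positive roots \cite{St}. All modules are finite dimensional unless they are modules over an enveloping algebra. We write $M^{[i]}$ for the pullback of a $G$-module $M$ along $F_0^i$.

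An operator $\theta$ on $M$ with $\theta^p=0$ is called \emph{free} if it makes $M$ a free $k[\theta]/(\theta^p)$-module. Failing to be free is a closed condition on $\theta$. Let $\Nil$ be the set of $X\in\fg$ with $X^{[p]}=0$. For a nonzero $G$-module $M$, the support variety $\VG(M)$ is the set of $X\in\Nil$ which are not free on $M$ \cite{FP}. It is a closed union of nilpotent orbits. By the Bala--Carter classification each nilpotent orbit is $F_0$-stable, and hence so is $\VG(M)$.

We use the following facts about finite groups, for which see \cite{C} and \cite[Chapter 5]{Be}. Let $D=k[u_1,\ldots,u_N]/(u_1^p,\ldots,u_N^p)$, with radical $I$. If $\theta\in I\setminus I^2$, then whether $\theta$ is free on a given module depends only on $\theta$ modulo $I^2$. When $D=kE$ for an elementary abelian $p$-group $E$, the classes which are not free on $M$, together with $0$, form the rank variety $V_E(M)\subseteq I/I^2=E\otimes_{\mathbb{F}_p}k$. It is a closed cone of dimension $c_E(M)$, and $V_E(M\otimes N)=V_E(M)\cap V_E(N)$. The support variety of a module $M$ for any finite group is the union of the images of the varieties $V_E(M)$, as $E$ runs over the elementary abelian $p$-subgroups. In particular its complexity is the largest of the numbers $c_E(M)$.

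From \cite[Lemma 2.4 and Theorems 3.4, 3.5]{So2} we take the following. There is a canonical $G$-equivariant bijection $\exp$ from $\Nil$ to the set of $g\in G$ with $g^p=1$. For each $X$, the map $t\mapsto\exp(tX)$ is a homomorphism $\Ga\to G$ with tangent vector $X$, and these homomorphisms commute for commuting elements of $\Nil$. Moreover, there is a parabolic subgroup $P$ with $G\cdot\fu_P=\Nil$ such that $\exp$ is a morphism on the nilradical $\fu_P$. The uniqueness of $\exp$ implies that it commutes with $F_0$ and $F$.

On a $G$-module we write $\exp(tX)=\sum_{j\ge0}t^jX^{(j)}$. Then $X^{(1)}=X$, $(cX)^{(j)}=c^jX^{(j)}$ and $(g\cdot X)^{(j)}=gX^{(j)}g^{-1}$. The operators $X^{(p^m)}$ commute and have zero $p$-th powers, and
\begin{equation}\label{digits}
X^{(j)}=\prod_m\frac{(X^{(p^m)})^{j_m}}{j_m!}\qquad\text{for } j=\sum_m j_mp^m,\quad 0\le j_m<p.
\end{equation}

Finally, for a weight $\lambda$ let $\Phi_\lambda=\{\alpha\in\Phi:\langle\lambda+\rho,\alpha^\vee\rangle\in p\mathbb{Z}\}$. Since $p$ is good, this is the root system of a Levi subgroup. If $P$ is any parabolic subgroup with that Levi factor, we put $\Orb_\lambda=G\cdot\fu_P$, which does not depend on $P$. For dominant $\lambda$, \cite[Theorem 6.2.1 and Proposition 7.4.1]{NPV} give
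\begin{equation}\label{npv}
\VG(L(\lambda))\subseteq\Orb_\lambda=\VG(H^0(\lambda))\subseteq\Nil.
\end{equation}

\section{Exponential Maps and Elementary Abelian Subgroups}

We grade every $G$-module by the weights of the cocharacter $\tau=2\rho^\vee$. A nonzero $X\in\fu$ has a \emph{leading term} $\overline{X}$, namely its nonzero component of least degree. That degree is positive.

\begin{lemma}\label{degree}
Let $X\in\fu\cap\Nil$ have leading term of degree $d$. Then on any $G$-module the operator $X^{(j)}$ is a sum of homogeneous operators of degree at least $jd$.
\end{lemma}

\begin{proof}
The map $t\mapsto X_t=t^{-d}\tau(t)\cdot X$ extends to a morphism $\mathbb{A}^1\to\Nil$, and for $t\ne0$ we have
\[
X_t^{(j)}=t^{-jd}\tau(t)X^{(j)}\tau(t)^{-1}.
\]
We must show that this has no pole at $t=0$. With $P$ as in the description of $\exp$, the map $G\times^P\fu_P\to\Nil$ is proper and surjective, and the pullback of $Y\mapsto Y^{(j)}$ along it is a morphism. Our curve lifts to $G\times^P\fu_P$ after passing to a finite cover of $\mathbb{A}^1$. Thus $X_t^{(j)}$ is regular on that cover, and so has no pole.
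\end{proof}

Call a subspace $\fe\subseteq\fg$ \emph{elementary} if it is commutative and lies in $\Nil$. Suppose that $\fe\subseteq\fu$ is elementary and $F$-stable. The filtration of $\fe$ by degree is defined over $\Fq$, so $\fe$ has a basis $X_1,\ldots,X_d$ of $F$-fixed vectors whose leading terms are linearly independent. We call such a basis \emph{adapted}, and write $d_a$ for the degree of $\overline{X}_a$. It defines a homomorphism
\[
\varepsilon:\Ga^d\to G,\qquad \varepsilon(s_1,\ldots,s_d)=\exp(s_1X_1)\cdots\exp(s_dX_d).
\]
We say that the subgroup $E=\varepsilon(\Fq^d)$ of $G^F$ is \emph{attached} to $\fe$. For related correspondences between subalgebras and subgroups see \cite{CLN} and \cite{Wa}.

\begin{lemma}\label{subgroups}
The map $\varepsilon$ is injective on points. Every elementary abelian $p$-subgroup of $G^F$ is $G^F$-conjugate to a subgroup of a group attached to some $F$-stable elementary subspace of $\fu$.
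\end{lemma}

\begin{proof}
Let $s\neq0$, and let $e$ be the least $d_a$ with $s_a\ne0$. By Lemma \ref{degree}, on a faithful module the component of $\varepsilon(s)-1$ of degree $e$ is $\sum_{d_a=e}s_a\overline{X}_a$. This is nonzero, which proves the first claim.

Let $E'\le G^F$ be elementary abelian, and let $\exp(X),\exp(Y)\in E'$. By equivariance $\exp(X)$ fixes $Y$, so it commutes with each $\exp(tY)$. Then each $\exp(tY)$ fixes $X$, and therefore $[X,Y]=0$. The elements of $\exp^{-1}(E')$ are also fixed by $F$, so they lie in a maximal $F$-stable elementary subspace $\fe$ of $\fg$.

Let $A\supseteq E'$ be the subgroup generated by $\exp(\fe)$. It is closed, connected, $F$-stable, commutative and killed by $p$, so it is a vector group. Its Lie algebra is then $F$-stable and elementary and contains $\fe$, and hence equals $\fe$. The group $A$ fixes an $\Fq$-point of $G/B$ by \cite[Proposition 15.2]{B}, so after conjugating by $G^F$ we may assume that $A\le U$. For an adapted basis of $\fe$, the map $\varepsilon:\Ga^d\to A$ is injective, and it is surjective because $\dim A=d$. It commutes with Frobenius, so $E'\le A^F=\varepsilon(\Fq^d)$.
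\end{proof}

For $E$ attached to $\fe$ we use the isomorphism
\[
E\otimes_{\mathbb{F}_p}k\xrightarrow{\ \sim\ }k^{dr},\qquad \varepsilon(s)\otimes c\mapsto(cs_a^{p^m})_{a,m},
\]
in which $1\le a\le d$ and $m\in\mathbb{Z}/r$. For $x=(x_{a,m})\in k^{dr}$ and $0\le i<r$, put
\begin{equation}\label{theta}
\pi_i(x)=\sum_a x_{a,i}F_0^i(X_a),\qquad
\Theta_i(x)=\pi_i(x)+\sum_{m\ge1}\sum_a x_{a,i+m}\,F_0^i(X_a)^{(p^m)}.
\end{equation}
The maps $\pi_i$ identify $E\otimes k$ with $\bigoplus_iF_0^i(\fe)$. On any given $G$-module the sum defining $\Theta_i(x)$ is finite, and $\Theta_i(x)^p=0$.

\begin{prop}\label{rank}
Let $M_0,\ldots,M_{r-1}$ be nonzero $G$-modules and let $M=\bigotimes_iM_i^{[i]}$. Then $x\in V_E(M)$ if and only if, for every $i$, the operator $\Theta_i(x)$ is not free on $M_i$.
\end{prop}

\begin{proof}
By the tensor product property it is enough to find $V_E(M_i^{[i]})$. Let $u_{a,m}$ act on $M_i^{[i]}$ as $X_a^{(p^m)}$. Choose $N\ge r$ such that these operators vanish for $m\ge N$, and let $D$ be the truncated polynomial algebra on the $u_{a,m}$ with $m<N$. By (\ref{digits}), $kE$ acts through the algebra homomorphism $kE\to D$ given by
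\[
\varepsilon(s)\mapsto\prod_{a,m}\ \sum_{j=0}^{p-1}\frac{(s_a^{p^m}u_{a,m})^j}{j!}\equiv1+\sum_{a,m}s_a^{p^m}u_{a,m}\pmod{I^2}.
\]
So an element of the radical of $kE$ with class $x\ne0$ is sent to $\sum_{a,m}x_{a,m}u_{a,m}$ modulo $I^2$, and this sum is not in $I^2$. Hence $x\in V_E(M_i^{[i]})$ exactly when the sum is not free.

Now $\exp(tX)$ acts on $M_i^{[i]}$ as $\exp(t^{p^i}F_0^i(X))$ acts on $M_i$. Thus $u_{a,m}$ acts as zero if $m<i$, and as $F_0^i(X_a)^{(p^{m-i})}$ otherwise. The sum therefore acts as $\Theta_i(x)$.
\end{proof}

We would like to discard the terms with $m\ge1$ in (\ref{theta}). The next lemma allows us to do so one term at a time, which is what keeps our bound on $p$ linear in $h$. It is a special case of a result of Avramov and Iyengar \cite{AI}, and arguments with a similar purpose appear in \cite{CLN} and \cite{So1}.

\begin{lemma}\label{negligible}
Let $x,y$ be commuting operators on a finite dimensional space $N$, with $x^p=0$ and $y^{p-1}=0$. Then $x$ is free if and only if $x+y$ is free.
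\end{lemma}

\begin{proof}
For $u\in\{x,x+y\}$, let $C(u)$ be the $2$-periodic complex with terms $N\oplus N$ whose differentials are the matrix $\left(\begin{smallmatrix}u&y\\0&u^{p-1}\end{smallmatrix}\right)$ and its adjugate. Up to signs, this is the cone of $y$ on the periodic complex with terms $N$ and differentials $u$ and $u^{p-1}$. As $y$ is nilpotent, $C(u)$ is acyclic if and only if the latter complex is, that is, if and only if $u$ is free.

The identity $(x+y)^p=x^p+y^p$ shows that there is a polynomial $c$ in $x,y$ with $(x+y)^{p-1}=x^{p-1}+yc=y^{p-1}-xc$. Then
\[
\begin{pmatrix}1&0\\-c&1\end{pmatrix}
\begin{pmatrix}x+y&y\\0&(x+y)^{p-1}\end{pmatrix}
\begin{pmatrix}1&0\\-1&1\end{pmatrix}
=\begin{pmatrix}x&y\\-y^{p-1}&x^{p-1}\end{pmatrix}.
\]
The outer factors have determinant $1$, and $y^{p-1}=0$ on $N$. Hence $C(x+y)\cong C(x)$.
\end{proof}

We say that $X\in\Nil$ is \emph{small} for a $G$-module $N$ if $X^{(j)}$ vanishes on $N$ for all $j\ge p(p-1)$.

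\begin{prop}\label{product}
In the situation of Proposition \ref{rank}, suppose that $F_0^i(X_a)$ is small for $M_i$, for all $a$ and $i$. Then the maps $\pi_i$ identify
\[
V_E(M)=\prod_{i=0}^{r-1}\left(F_0^i(\fe)\cap\VG(M_i)\right).
\]
In particular $c_E(M)=\sum_i\dim(\fe\cap\VG(M_i))$.
\end{prop}

\begin{proof}
If $X$ is small, then $X^{(p^m)}=0$ for $m\ge2$, and $(X^{(p)})^{p-1}=0$ by (\ref{digits}). Repeated use of Lemma \ref{negligible} shows that $\Theta_i(x)$ is free on $M_i$ if and only if $\pi_i(x)$ is. The last statement holds because $\VG(M_i)$ is $F_0$-stable.
\end{proof}

\begin{defn}\label{ideals}
Let $\mathcal{A}$ be the set of $F$-stable elementary subspaces of $\fu$ which are normalized by $SU$.
\end{defn}

If $\delta=1$, the members of $\mathcal{A}$ are the abelian ideals of $Lie(B)$ contained in $\fu$. They correspond to the sets of positive roots which are closed upwards and in which no two roots have a root as their sum. In particular they do not depend on $q$.

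We come to the main result of this section. The passage to leading terms in its proof goes back to Malcev's work on commutative subalgebras (see \cite{PS}), and plays the role of the associated graded algebra in \cite{LN}.

\begin{thm}\label{comparison}
Let $M_0,\ldots,M_{r-1}$ be nonzero $G$-modules and let $M=\bigotimes_iM_i^{[i]}$. Then
\[
c_{G^F}(M)\le\max_{\fa\in\mathcal{A}}\ \sum_{i=0}^{r-1}\dim\left(\fa\cap\VG(M_i)\right).
\]
Equality holds if $\delta\,|\langle\mu,\alpha^\vee\rangle|<p(p-1)$ for all roots $\alpha$ and all weights $\mu$ of the $M_i$.
\end{thm}

\begin{proof}
For a subspace $\fe\subseteq\fu$ write $n(\fe)=\sum_i\dim(\fe\cap\VG(M_i))$. By Lemma \ref{subgroups}, for the inequality we need only bound $c_E(M)$ when $E$ is attached to an $F$-stable elementary subspace $\fe\subseteq\fu$.

Let $\overline{\fe}$ be the span of the leading terms $\overline{X}_a$. It is $F$-stable, and it is elementary because it is the limit of $\tau(t)\cdot\fe$ as $t\to0$. We first show that $c_E(M)\le n(\overline{\fe})$. For $t\ne0$ and $y\in k^{dr}$, put $x(t,y)=(t^{-d_a}y_{a,m})$ and
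\[
\Theta_i(t,y)=\tau(t)\,\Theta_i(x(t,y))\,\tau(t)^{-1}\in\operatorname{End}_k(M_i).
\]
By Lemma \ref{degree}, the term of (\ref{theta}) indexed by $a$ and $m\ge1$ contributes a polynomial divisible by $t^{(p^m-1)d_a}$. Therefore $\Theta_i(t,y)$ is a polynomial in $t$ and $y$, and
\[
\Theta_i(0,y)=\sum_ay_{a,i}F_0^i(\overline{X}_a).
\]

Let $Z\subseteq\mathbb{A}^1\times k^{dr}$ be the closure of the set of $(t,y)$ with $t\neq0$ and $x(t,y)\in V_E(M)$. That set is isomorphic to $\mathbb{G}_m\times V_E(M)$. Since $V_E(M)$ is a cone, each component of $Z$ contains $(0,0)$, so the fibre $Z_0$ over $t=0$ has dimension at least $c_E(M)$. By Proposition \ref{rank}, no $\Theta_i(t,y)$ is free at a point of $Z$ with $t\ne0$. As this is a closed condition, the same is true on $Z_0$. The $\overline{X}_a$ are linearly independent, so $Z_0$ embeds in $\prod_i(F_0^i(\overline{\fe})\cap\VG(M_i))$. This gives $c_E(M)\le n(\overline{\fe})$.

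Now let $Y$ be the closure of the $SU$-orbit of $\overline{\fe}$ in the Grassmannian of $\fu$. It is a projective variety defined over $\Fq$, it has an $\Fq$-point, and it consists of elementary subspaces. The group $SU$ is connected, solvable and $\Fq$-split, so by \cite[Proposition 15.2]{B} it fixes an $\Fq$-point $\fa$ of $Y$. Thus $\fa\in\mathcal{A}$. The function $n$ is constant on orbits, and it is upper semicontinuous because the $\VG(M_i)$ are closed cones. Hence $n(\overline{\fe})\le n(\fa)$, and the inequality is proved.

Assume now the condition on weights, and let $\fa\in\mathcal{A}$. The weight spaces of $S$ on $\fa$ are $F$-stable and homogeneous for $\tau$, so $\fa$ has an adapted basis $X_1,\ldots,X_d$ of $S$-weight vectors. Each $X=F_0^i(X_a)$ lies in the sum of the root spaces over a single $\sigma$-orbit $O$. If the roots in $O$ are pairwise orthogonal, put $\gamma=\sum_{\alpha\in O}\alpha^\vee$. Otherwise $O=\{\alpha,\sigma\alpha\}$ with $\alpha+\sigma\alpha$ a root, and we put $\gamma=2(\alpha+\sigma\alpha)^\vee$.

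In both cases $\gamma$ is a sum of at most $\delta$ coroots and $X$ has $\gamma$-weight $2$. The $\gamma$-weights of $M_i$ are less than $p(p-1)$ in absolute value, while $X^{(j)}$ raises them by $2j$. So $X$ is small for $M_i$. By Proposition \ref{product}, the group $E$ attached to this basis has $c_E(M)=n(\fa)$. Hence $c_{G^F}(M)\ge n(\fa)$.
\end{proof}

\begin{remark}
A nilpotent orbit meets $\fu$ in a variety of half its dimension. For $q=p$, Theorem \ref{comparison} therefore contains the inequality $c_{G^F}(M)\le\frac12c_{G_{(1)}}(M)$ of \cite{LN}. For the trivial module of $GL_n(p)$ with $p\ge n$, that inequality gives $\binom n2$, whereas the theorem gives the true value $\lfloor n^2/4\rfloor$.
\end{remark}

\section{Simple Modules for the First Frobenius Kernel}

To apply Theorem \ref{comparison} to simple modules we need the first inclusion of (\ref{npv}) to be an equality. This is proved in \cite{DNP} for $p\geq h$ assuming Lusztig's character formula, and here we give an argument which avoids that assumption. It uses projective dimension over hypersurfaces in the enveloping algebra, in the manner of Negron and Pevtsova \cite{NP}, except that the equation of the hypersurface is allowed to involve the Casimir operator.

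Let $A=U(\fg)$. For a nonzero central element $f\in A$ write $A_f=A/Af$. For $X\in\fg$, the element $\xi(X)=X^p-X^{[p]}$ is central and annihilates every $G$-module. The map $\xi$ is additive, and $\xi(tX)=t^p\xi(X)$.

\begin{lemma}\label{closed}
Let $M$ be a finite dimensional $A$-module, and let $\mathcal{Z}$ be a finite dimensional space of central elements of $A$ annihilating $M$. Then the set of $f\in\mathcal{Z}\setminus\{0\}$ such that $M$ has infinite projective dimension over $A_f$ is closed in $\mathcal{Z}\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $Q$ be the Chevalley--Eilenberg resolution of $M$, a bounded complex of finitely generated free $A$-modules, and let $f_1,\ldots,f_m$ be a basis of $\mathcal{Z}$. We use the constructions of \cite[Theorems 7.1 and 7.2]{E}, whose proofs require only that the $f_j$ be central. The first gives $A$-linear maps $h_\nu:Q\to Q$ of degree $2|\nu|-1$, for $\nu\in\mathbb{N}^m$, such that $h_0$ is the differential and
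\[
\Big(\sum_\nu a^\nu h_\nu\Big)^2=\sum_ja_jf_j
\]
identically in $a=(a_1,\ldots,a_m)$. If $f=\sum a_jf_j\neq0$, then $f$ is not a zero divisor. The second construction then shows that the modules $\bigoplus_{l\ge0}A_f\otimes_AQ_{n-2l}$, with differential induced by $\sum a^\nu h_\nu$, form a free resolution of $M$ over $A_f$.

This resolution is $2$-periodic in degrees above $\dim\fg$. The periodicity is induced by a class $\chi\in\operatorname{Ext}^2_{A_f}(M,M)$, which therefore acts bijectively on $\operatorname{Ext}^n_{A_f}(M,N)$ for large $n$ and every $N$. If $\operatorname{Ext}^n_{A_f}(M,M)$ vanishes for large $n$, then $\chi$ is nilpotent, and so $M$ has finite projective dimension. The converse is clear. For large $n$, however, $\operatorname{Ext}^n_{A_f}(M,M)$ is the cohomology of the $\mathbb{Z}/2$-graded space $\operatorname{Hom}_A(Q,M)$ for the differential induced by $\sum a^\nu h_\nu$. This space is finite dimensional and the differential is polynomial in $a$, so the cohomology is nonzero on a closed set.
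\end{proof}

\begin{lemma}\label{free}
Let $0\ne X\in\Nil$ be free on a $G$-module $M$. Then $M$ has finite projective dimension over $A_{\xi(X)}$.
\end{lemma}

\begin{proof}
Tensoring the relative Koszul complex of the pair $(\fg,kX)$ with $M$ gives a finite resolution of $M$ with terms
\[
A\otimes_{k[X]}\left(\Lambda^j(\fg/kX)\otimes M\right).
\]
Each $\Lambda^j(\fg/kX)\otimes M$ is free over $k[X]/(X^p)$, because $M$ is. Since $\xi(X)=X^p$, every term is a free $A_{\xi(X)}$-module.
\end{proof}

\begin{prop}\label{kernel}
If $p$ is odd, then $\VG(L(\lambda))=\Orb_\lambda$ for every dominant weight $\lambda$.
\end{prop}

\begin{proof}
Put $L=L(\lambda)$. The Casimir operator of the invariant form is $G$-invariant, so it acts on $L$ by a scalar. Let $c$ be one half of the difference between the operator and this scalar, so that $cL=0$. We identify $U(\ft)$ with $k[\ft^*]$, and use the same letter for a weight and its differential. If $\fu^-$ is the opposite of $\fu$, then $c$ is congruent modulo $\fu^-A$ to the function
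\[
\overline{c}(\mu)=\tfrac12(\mu+\rho,\mu+\rho)-\tfrac12(\lambda+\rho,\lambda+\rho).
\]

Let $H\in\ft$ correspond to $\lambda+\rho$ under the form. It is $\mathbb{F}_p$-rational, so $H^{[p]}=H$. The roots vanishing on $H$ are exactly those in $\Phi_\lambda$. Put
\[
f=\xi(H)+c,\qquad \overline{f}=H^p-H+\overline{c}\in k[\ft^*].
\]
The polynomial $\overline{f}$ is nonzero, of degree $p$ or $2$, and it vanishes at $\lambda$. Its differential there is $-H+H=0$. So the ring $R=k[\ft^*]/(\overline{f})$ is not regular at $\lambda$.

We claim that $L$ has infinite projective dimension over $A_f$. Suppose that it does not. The algebra $A_f$ is graded by the weight lattice, and $L$ then has a finite resolution $Q$ by graded projective modules. By the PBW theorem, $A$ is free over $U(\fu^-)$ and $A/\fu^-A$ is free as a left $k[\ft^*]$-module. The element $f$ acts on $A/\fu^-A$ as $\overline{f}$, and hence injectively. It follows that $H_j(\fu^-,A_f)=0$ for $j>0$, and that $H_0(\fu^-,A_f)$ is a free $R$-module.

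Thus $H_0(\fu^-,Q)$ is a bounded complex of projective $R$-modules, graded by weights, with homology $H_*(\fu^-,L)$. Since $\lambda$ is the highest weight of $L$, the component of weight $\lambda$ has homology only in degree $0$, where it is the one dimensional space $L_\lambda$. So the residue field of $R$ at $\lambda$ has finite projective dimension. This forces $R$ to be regular at $\lambda$, a contradiction which proves the claim.

Let $\mathcal{Z}$ be the span of $c$ and $\xi(\fg)$, and let $\Sigma\subseteq\mathcal{Z}\setminus\{0\}$ be the closed set given by Lemma \ref{closed} for $L$. It contains $f$, and it is stable under $G$ and under nonzero scalars. Let $P$ be a parabolic subgroup whose Levi factor has root system $\Phi_\lambda$, and let $0\ne X\in\fu_P$. No root of $\fu_P$ vanishes on $H$, so the orbit of $H$ under the unipotent radical of $P$ is $H+\fu_P$. Hence for all $t\ne0$ we have
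\[
t^p\left(\xi(H+t^{-1}X)+c\right)=\xi(tH+X)+t^pc\in\Sigma.
\]
Letting $t\to0$ gives $\xi(X)\in\Sigma$. Now $X\in\Nil$ by (\ref{npv}), so $X$ is not free on $L$ by Lemma \ref{free}. This shows that $\Orb_\lambda=G\cdot\fu_P\subseteq\VG(L)$, and the opposite inclusion is part of (\ref{npv}).
\end{proof}

\section{Complexity and Support of Simple Modules}

Every simple $kG^F$-module is the restriction of some $L(\lambda)$, where
\[
\lambda=\sum_{i=0}^{r-1}p^i\lambda_i,\qquad 0\le\langle\lambda_i,\alpha^\vee\rangle<p\ \text{ for all simple roots }\alpha,
\]
and $L(\lambda)\cong\bigotimes_iL(\lambda_i)^{[i]}$ \cite{St}. We keep this notation for the rest of the paper, and recall the set $\mathcal{A}$ from Definition \ref{ideals}.

\begin{thm}\label{main}
Suppose that $p$ is odd and $p>\delta(h-1)$. Then every simple $kG^F$-module $L(\lambda)$ satisfies
\[
c_{G^F}(L(\lambda))=\max_{\fa\in\mathcal{A}}\ \sum_{i=0}^{r-1}\dim\,(\fa\cap\Orb_{\lambda_i}).
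\]
For an arbitrary good prime the right hand side is an upper bound. It is attained whenever $p$ is odd and $\delta\langle\lambda_i,\alpha_0^\vee\rangle<p(p-1)$ for all $i$.
\end{thm}

\begin{proof}
The upper bound follows from Theorem \ref{comparison} and (\ref{npv}). If $\mu$ is a weight of $L(\lambda_i)$ and $\alpha$ is a root, then $|\langle\mu,\alpha^\vee\rangle|\le\langle\lambda_i,\alpha_0^\vee\rangle$. So the last statement follows from Theorem \ref{comparison} and Proposition \ref{kernel}. Finally, $\langle\lambda_i,\alpha_0^\vee\rangle\le(p-1)(h-1)$, so the condition in the last statement holds for every $\lambda$ once $p>\delta(h-1)$.
\end{proof}

By (\ref{npv}), the same statements hold for $\bigotimes_iH^0(\lambda_i)^{[i]}$. For larger primes we can describe the support variety itself.

\begin{thm}\label{support}
Suppose that $p$ is odd and $p>\langle\rho,2\rho^\vee\rangle$. If $E$ is attached to an $F$-stable elementary subspace $\fe\subseteq\fu$, then
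\[
V_E(L(\lambda))=\prod_{i=0}^{r-1}\left(F_0^i(\fe)\cap\Orb_{\lambda_i}\right).
\]
The support variety of $L(\lambda)$ over $G^F$ is the union of the images of these varieties.
\end{thm}

\begin{proof}
Any $X\in\Nil$ has weight $2$ for an associated cocharacter $\gamma$ of the derived group. The dominant conjugate of $\gamma$ takes values in $\{0,1,2\}$ on the simple roots \cite[\S5]{J}. Therefore any two $\gamma$-weights of $L(\lambda_i)$ differ by at most
\[
2\langle\lambda_i,2\rho^\vee\rangle\le2(p-1)\langle\rho,2\rho^\vee\rangle<2p(p-1).
\]
So every element of $\Nil$ is small for $L(\lambda_i)$. Now apply Propositions \ref{product} and \ref{kernel}, and Lemma \ref{subgroups}.
\end{proof}

We next evaluate the formula of Theorem \ref{main} for three families of groups. For $GL_n$, write $\lambda_i=(\lambda_{i,1},\ldots,\lambda_{i,n})$, and let $m_i$ be the largest number of the integers $\lambda_{i,j}-j$ which lie in one residue class modulo $p$.

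\begin{cor}\label{classical}
Let $p$ be odd. In (1) and (2), put $\kappa_i=\min(n-m_i,\lfloor n/2\rfloor)$.
\begin{enumerate}
\item For $GL_n(q)$ with $p\ge n$, the complexity of $L(\lambda)$ is $\sum_i\kappa_i(n-\kappa_i)$.

\item For $GU_n(q)$ with $p>2n-2$, the same formula holds if $n$ is even. If $n=2l+1$, the complexity is $\sum_ic_i$, where $c_i=\kappa_i(n-1-\kappa_i)$ if $m_i>l$, and $c_i=l^2+1$ if $m_i\le l$.

\item For $Sp_{2n}(q)$ with $p>2n$, let $a_i$ be the number of the $n$ standard coordinates of $\lambda_i+\rho$ which are divisible by $p$, and put $\kappa_i=\min(n,2n-2a_i)$. Then the complexity of $L(\lambda)$ is $\frac12\sum_i\kappa_i(2n+1-\kappa_i)$.
\end{enumerate}
\end{cor}

\begin{proof}
For $GL_n$, let $\mu_1\ge\mu_2\ge\cdots$ be the multiplicities of the residues of the $\lambda_{i,j}-j$, so that $\mu_1=m_i$. These are the block sizes of the Levi subgroup with roots $\Phi_{\lambda_i}$. Hence a nilpotent matrix $N$ lies in $\Orb_{\lambda_i}$ if and only if $\dim\ker N^j\ge\mu_1+\cdots+\mu_j$ for all $j$. If $N^2=0$, this says that $N$ has rank at most $n-m_i$.

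(1) Every abelian ideal lies in an upper right block of size $a\times(n-a)$. The matrices of rank at most $j\le\min(a,n-a)$ in such a block form a variety of dimension $j(n-j)$. So all the summands in Theorem \ref{main} are largest when $a=\lfloor n/2\rfloor$, and they are then equal to $\kappa_i(n-\kappa_i)$.

(2) By the fixed point argument in the proof of Theorem \ref{comparison}, applied to $B$ over $k$, no elementary subspace of $\fu$ gives a larger sum than the one found in (1). If $n$ is even, the square block is $F$-stable and gives that sum.

Now let $n=2l+1$. Write $z=l+1$ and $j'=n+1-j$, and let $e_{ab}$ denote the matrix units. Let $\fa\in\mathcal{A}$. The weight spaces of $S$ outside the upper right $l\times l$ block are spanned by the pairs $e_{ab},e_{b'a'}$ with $a<b\le z$. Since $F$ interchanges the two lines, if $\fa$ meets such a weight space then it contains some $X=e_{ab}+ce_{b'a'}$ with $c\neq0$.

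If $b<z$, then bracketing $X$ with $e_{bz}$ and $e_{zb'}$ shows that $\fa$ contains $e_{az}$ and $e_{za'}$. If $b=z$ and $a>1$, then bracketing with $e_{1a}$ and $e_{a'n}$ shows that $\fa$ contains $e_{1z}$ and $e_{zn}$. In each case the two elements do not commute. So $\fa$ lies in the span of the $l\times l$ block and a single $F$-fixed vector $X=e_{1z}+ce_{zn}$ with $c\neq0$. This span belongs to $\mathcal{A}$, so we may assume that it equals $\fa$.

Let $Y$ lie in the block, and let $j$ be the rank of the matrix left when its first row and last column are deleted. For $s\ne0$, the matrix $sX+Y$ has rank $j+2$, its square has rank $1$, and its cube is zero. If $m_i\le l$, it follows that all of $\fa$ lies in $\Orb_{\lambda_i}$, which gives $l^2+1$. If $m_i>l$, then $\kappa_i=n-m_i\le l$, and the part of $\fa\cap\Orb_{\lambda_i}$ with $s=0$ has dimension $\kappa_i(2l-\kappa_i)$. On the part with $s\ne0$ we have $j\le\kappa_i-2$, so if that part is nonempty its dimension is at most
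\[
2l+(\kappa_i-2)(2l-\kappa_i)=\kappa_i(2l-\kappa_i)-2(l-\kappa_i).
\]
Hence $\dim(\fa\cap\Orb_{\lambda_i})=\kappa_i(2l-\kappa_i)$ in this case.

(3) Identify $\fg$ with $S^2V$, where $V$ is the natural module. Every abelian ideal lies in the nilradical of the Siegel parabolic, which is the space of symmetric $n\times n$ matrices. The Levi subgroup with roots $\Phi_{\lambda_i}$ is the product of $Sp_{2a_i}$ and general linear groups. So the largest isotropic subspace $W$ in the flag of a corresponding parabolic subgroup $P$ has dimension $n-a_i$. An element of $\fu_P$ maps $W^\perp$ into $W$, and so has rank at most $2n-2a_i$.

Conversely, let $w_1,\ldots,w_{n-a_i}$ be a basis of $W$, and put $b=\min(a_i,n-a_i)$. Let $v_1,\ldots,v_b$ be a basis of an isotropic subspace of a complement to $W$ in $W^\perp$. Then $\sum_{j\le b}w_jv_j+\sum_{j>b}w_j^2$ lies in $\fu_P$, has square zero, and has rank $n-a_i+b=\kappa_i$. Elements of $\fg$ with square zero and the same rank are conjugate. Therefore $\Orb_{\lambda_i}$ meets the Siegel nilradical in the symmetric matrices of rank at most $\kappa_i$, and these form a variety of dimension $\frac12\kappa_i(2n+1-\kappa_i)$.
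\end{proof}

For instance, when $p\geq5$, part (2) shows that a simple module for $SU_3(p)$ is periodic and not projective exactly when $\Phi_\lambda$ has type $A_1$, in agreement with \cite{FJ}. Our last example shows that the upper bound in Theorem \ref{main} need not be attained when $p$ is small.

\begin{ex}
Let $G^F=GL_4(2)$ and $\lambda=(1,0,0,-1)$, so that $L=L(\lambda)$ is the $14$-dimensional module $\mathfrak{sl}_4/k$. Here $m_0=2$, and the formula of Corollary \ref{classical}(1) would give complexity $4$. The group $GL_4(2)\cong A_8$ has $2$-rank $4$. Up to conjugacy its only elementary abelian subgroup of that rank is the group $E$ generated by the $1+Y_j$, where $Y_1,\ldots,Y_4$ are the matrix units $e_{13},e_{14},e_{23},e_{24}$ of the upper right block.

Let $\theta=\sum_jc_j\left((1+Y_j)-1\right)\in kE$, where the $c_j$ are chosen so that the $2\times2$ block $Y=\sum_jc_jY_j$ is invertible. Then $\theta$ is free on the natural module, and hence on $\mathfrak{gl}_4$, where it acts by
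\[
\theta(Z)=\sum_jc_j(Y_jZ+ZY_j+Y_jZY_j).
\]
It follows that $\ker\theta/\operatorname{im}\theta$ on $\mathfrak{sl}_4$ is one dimensional. If $\theta(Z)$ is the identity matrix, then the class of the identity in this space is nonzero exactly when $\operatorname{tr}Z\ne0$. In that case $\theta$ is free on $L$.

Regarding the $Y_j$ as $2\times2$ matrices, we may take $Z$ to have lower left block $Y^{-1}$, upper left block $\sum_jc_j(Y_jY^{-1})^2$, and all other entries zero. Then
\[
\operatorname{tr}Z=\frac{c_1c_4^2+c_4c_1^2+c_2c_3^2+c_3c_2^2}{(c_1c_4+c_2c_3)^2},
\]
which is not identically zero. So $V_E(L)$ is a proper subvariety of $E\otimes k$, and the complexity of $L$ is at most $3$.
\end{ex}

\end{document}
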